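\documentclass[11pt,a4paper,leqno]{article}
\usepackage{a4wide,latexsym,amsmath,amssymb}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newenvironment{proof}{\medskip\par\noindent{\bf Proof.}}{\hfill $\Box$\medskip\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ts}{\tilde{\sigma}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{On the exact quantization condition for a $q$-difference operator with small divisors: local $\mathbb{P}^1\times\mathbb{P}^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\small\begin{center}{\bf Abstract}\end{center}
\noindent We study the operator $e^{X}+e^{-X}+e^{P}+me^{-P}$, $[X,P]=i\hbar$, which quantizes the mirror curve of local $\mathbb{P}^1\times\mathbb{P}^1$. Wang, Zhang and Huang conjectured an exact quantization condition for its eigenvalues, built from the Nekrasov--Shatashvili free energy at $\hbar$ and at $4\pi^2/\hbar$. For real $\hbar$ both series contain small divisors. We show that these divisors compensate each other, and we prove that the $n$-th eigenvalue satisfies the $n$-th condition for every $\hbar>0$, $m>0$ and $n\ge0$. The eigenvalue equation is studied together with a second $q$-difference equation, linked to it by a $q$-Laplace transform. A conservation law extracts one half of the condition from each equation.\medskip

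\noindent Key words: $q$-difference equations, $q$-Laplace transform, small divisors, quantum mirror curves, relativistic Toda chain, exact quantization conditions.\\
\noindent 2020 MSC: 39A13, 39A70, 81Q10, 81T30.}\bigskip

\section{Introduction}

Quantizing the mirror curve of a toric Calabi--Yau threefold produces a difference operator on the line. A.~Grassi, Y.~Hatsuda and M.~Mari\~no \cite{GHM} predicted that its spectrum is governed by the enumerative invariants of the threefold. For local $\mathbb{P}^1\times\mathbb{P}^1$ the operator is
\begin{equation}\label{O}
e^{X}+e^{-X}+e^{P}+m\,e^{-P},\qquad [X,P]=i\hbar,\quad \hbar>0,\quad m>0 .
\end{equation}
Its spectrum is discrete \cite{KM,LST}, and we write $E_0\le E_1\le\cdots$ for the eigenvalues themselves (not for their logarithms). The eigenvalue equation is a $q$-difference equation with $q=e^{i\hbar}$ on the unit circle. It is also the Baxter equation of the relativistic Toda chain with two particles.

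Completing a proposal of N.~Nekrasov and S.~Shatashvili \cite{NS}, X.~Wang, G.~Zhang and M.-x.~Huang \cite{WZH} conjectured that $E=E_n$ satisfies
\begin{equation}\label{WZH}
\frac{t_1t_2}{\hbar}-\frac{2\pi^2}{3\hbar}-\frac{\hbar}{6}+f(t_1,t_2,\hbar)
+f\Big(\frac{2\pi t_1}{\hbar},\frac{2\pi t_2}{\hbar},\frac{4\pi^2}{\hbar}\Big)=2\pi\Big(n+\frac12\Big);
\end{equation}
see also \cite{HM} for arbitrary $m$. Here $t_1=2\log E-2(1+m)E^{-2}-\cdots$ and $t_2=t_1-\log m$ are given by the quantum mirror map \cite{ACDKV}. The series $f$ is obtained from the Nekrasov--Shatashvili free energy $F(t_1,t_2,\hbar)$ by
\begin{equation}\label{f}
f(t_1,t_2,\hbar)=-2(\partial_1F)(t_1,t_2,\hbar)-2(\partial_1F)(t_2,t_1,\hbar)
=2\cot\frac{\hbar}{2}\,(e^{-t_1}+e^{-t_2})+\cdots .
\end{equation}
Both objects are defined below. The series $F$ is known to be symmetric in $t_1,t_2$ (fibre-base duality, see \cite{NO,Ar,FOS}), so that (\ref{f}) is the usual expression $-2(\partial_1+\partial_2)F$. Our proofs use (\ref{f}) as it stands and do not need this symmetry.

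The coefficients of $f$ contain the divisors $1-q^k$, $k\ge1$. Each of the two series in (\ref{WZH}) is therefore undefined when $\hbar/2\pi$ is rational, and it can have zero radius of convergence when $\hbar/2\pi$ is a Liouville number. The poles are known to cancel term by term in the sum \cite{WZH}, by a mechanism similar to that of \cite{KaM}. That observation gives neither convergence nor a link with the spectrum.

Condition (\ref{WZH}) has been confirmed numerically to high precision \cite{WZH,HM}, and a heuristic derivation by exact WKB methods was proposed in \cite{KP}. Its analogue for the non-relativistic Toda chain, where no small divisors occur, was treated in \cite{KT}. The closest rigorous works are the following. R.~Kashaev and S.~Sergeev \cite{KS} obtained spectral equations for (\ref{O}) at complex values of $\hbar$. O.~Babelon, K.~Kozlowski and V.~Pasquier \cite{BKP} gave quantization conditions for the $q$-Toda chain in terms of auxiliary nonlinear integral equations. C.~Doran, M.~Kerr and S.~Sinha Babu \cite{DKS} produced eigenvalues from periods of the mirror curve at $\hbar=2\pi$. For arbitrary real $\hbar$, the Weyl law is proved in \cite{LST}. To our knowledge, (\ref{WZH}) has remained open for general real $\hbar$.\medskip

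We prove that for Diophantine $\hbar/2\pi$ the series $f$ converges for large $t_1,t_2$, and that it continues analytically to a domain containing the images of all the eigenvalues (Theorem~\ref{teoNS}). The left-hand side of (\ref{WZH}) then extends smoothly to all $\hbar>0$ (Theorem~\ref{teoSD}). Our main result, Theorem~\ref{main}, states that
\begin{center}
\emph{the eigenvalue $E_n$ satisfies (\ref{WZH}) for all $\hbar>0$, $m>0$ and $n\ge0$,}
\end{center}
and that every sufficiently large solution of (\ref{WZH}) is an eigenvalue.

The plan of the proof has a parallel in the work of A.~Lastra, S.~Malek and J.~Sanz \cite{LMS} on $q$-difference-differential equations with small divisors and $|q|>1$. They attach to their problem a transformed one, examine it once near the origin and once at infinity, and carry the information across by a $q$-Laplace transform. For $|q|=1$ we use the $q$-Laplace transform with Gaussian kernel, which is a Fourier transform up to Gaussian factors. The transformed equation has the same shape as the original one, with $t_1$ and $t_2$ exchanged. Near the origin of the logarithmic variable, each equation splits into two first order equations, and their small divisors build up one of the two terms in (\ref{f}). At infinity, each equation contributes a single unknown phase. A conservation law relates the two regimes, and the $q$-Laplace transform shows that the two phases cancel. It follows that the left-hand side of (\ref{WZH}), evaluated at $E_n$, does not depend on $m$. We compute it by letting $m$ tend to $0$.

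Section~\ref{secL} deals with the $q$-Laplace transform, and Section~\ref{secR} with an auxiliary Riccati equation. In Section~\ref{secF} we express the free energy through that equation, and in Section~\ref{secSD} we remove the small divisors. The eigenfunctions are estimated in Section~\ref{secE}, and the conservation law occupies Section~\ref{secC}. The main result is stated and proved in Section~\ref{secM}.

The following notation is used throughout:
$$
\hbar=2\pi b^2,\quad q=e^{i\hbar},\quad \mu=\sqrt m=e^{2\pi br},\quad u=e^{2\pi bx},\quad
(\sigma\varphi)(x)=\varphi(x-ib),\quad \omega=b+b^{-1},
$$
with $b>0$, $r\in\R$. A tilde means that $b$ is replaced by $1/b$, with $r$ unchanged. We call $b$ \emph{Diophantine} if $|\sin \pi kb^2|\ge ck^{-N}$ for some $c,N>0$ and all $k\ge1$. Such $b$ are dense, and $1/b$ is Diophantine with $b$. For $a=(a_1,a_2)$ we put $a^\dagger=(a_2,a_1)$. Finally, $\hat\varphi(p)=\int_\R\varphi(x)e^{-2\pi ixp}dx$.

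\section{A $q$-Laplace transform for $|q|=1$}\label{secL}

Let $x_0\in\R$, $h>0$, and let $g$ be holomorphic and bounded on the half-strip $\re x\ge x_0$, $|\im x|\le h$. For real $s$ we put
$$
(\mathcal{L}g)(s)=e^{-i\pi/4}\int_{x_0-ih}^{+\infty+ih}e^{i\pi(x-s)^2}g(x)\,dx .
$$

\begin{prop}\label{propL}
Let $0<c<c'<2\pi h$. If $g(x)=Ce^{-cx}+O(e^{-c'\re x})$ on the half-strip, then
$$(\mathcal{L}g)(s)=Ce^{ic^2/4\pi}e^{-cs}+O(e^{-c's}),\qquad s\to+\infty.$$
\end{prop}

\noindent{\bf Remark:} For $c=2\pi bk$ the multiplier is $q^{k^2/2}$. Thus $\mathcal{L}$ acts on the powers of $1/u$ as a $q$-Laplace transform of order 1. For $q>1$ the Gaussian kernel is the one used in \cite{Zh}.

\begin{proof}
Integrate along the broken line through $x_0-ih$, $s-h-ih$, $s+h+ih$, $+\infty+ih$. On it the kernel is $O(e^{-2\pi h|\re x-s|})$, so the remainder in $g$ contributes $O(e^{-c's})$. For the main term, prolonging the path to $-\infty-ih$ costs $O(e^{-2\pi hs})$. The complete Gaussian integral equals $e^{i\pi/4}e^{ic^2/4\pi}e^{-cs}$.
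\end{proof}

\section{An auxiliary Riccati equation and the quantum mirror map}\label{secR}

With $X=2\pi bx$ and $P=-ib\,\partial_x+\log\mu$, the eigenvalue equation of (\ref{O}) reads
\begin{equation}\label{eq}
\sigma\psi+\sigma^{-1}\psi=T\psi,\qquad T=(E-u-u^{-1})/\mu .
\end{equation}
A function of $u$ is the same thing as a $\ts$-invariant function of $x$, and $\sigma u=u/q$.

\begin{lemma}\label{lemR}
Let $E\in\R$, $\eta>0$, and let $\mathcal{A}$ be an open annulus centred at $0$, possibly unbounded, on which $|T|\ge2+\eta$.\\
1) The equation
\begin{equation}\label{ric}
y(u)+1/y(qu)=T(u)
\end{equation}
has on $\mathcal{A}$ a unique holomorphic solution $y_+$ with $|y_+|\ge1+\eta$, and a unique one $y_-$ with $|y_-|\le(1+\eta)^{-1}$. Locally they are holomorphic in $(u,E,\mu)$ and smooth in $(u,E,\mu,\hbar)$.\\
2) Every holomorphic solution of (\ref{eq}) on the vertical strip $\{x:u\in\mathcal{A}\}$ is in a unique way a sum $\psi_++\psi_-$ with $\sigma\psi_\pm=y_\pm\psi_\pm$, namely
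\begin{equation}\label{proj}
\psi_\pm=\pm\frac{\sigma\psi-y_\mp\psi}{y_+-y_-}.
\end{equation}
The maps $\psi\mapsto\psi_\pm$ commute with $\ts$ and with multiplication by $\sigma$-invariant functions. Each of the substitutions $\psi(x)\mapsto\psi(-x)$ and $\psi(x)\mapsto\overline{\psi(\bar x)}$ exchanges the two components.
\end{lemma}

\begin{proof}
1) The map $y\mapsto T(u)-1/y(qu)$ preserves the condition $|y|\ge1+\eta$ and contracts uniform distances by the factor $(1+\eta)^{-2}$. Its fixed point $y_+$ is the limit of the iterates $y^{(j)}$ of $y^{(0)}=T$. The function $y^{(j)}$ only involves $T(u),\dots,T(q^ju)$. Hence, on a compact subannulus, the geometric bound for $y^{(j+1)}-y^{(j)}$ persists for $(E,\mu)$ in a small complex neighbourhood and $|\im\hbar|\le c/(j+1)$. By Cauchy's inequalities all derivatives converge as well. Let $y^*$ be the solution constructed in this way with $q^{-1}$ in place of $q$. Then $y_-(u)=1/y^*(u/q)$.

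2) Put
\begin{equation}\label{mat}
M=\begin{pmatrix}\sigma T&-1\\1&0\end{pmatrix},\qquad
G=\begin{pmatrix}y_+&y_-\\1&1\end{pmatrix},\qquad
\Lambda=\begin{pmatrix}y_+&0\\0&y_-\end{pmatrix}.
\end{equation}
Equation (\ref{eq}) says that $\sigma$ acts on the column $(\sigma\psi,\psi)^t$ as $M$. Equation (\ref{ric}) says that $\sigma y_\pm+1/y_\pm=\sigma T$, that is, $MG=(\sigma G)\Lambda$. This gives the decomposition and (\ref{proj}), from which the commutation rules follow. The last assertion holds because $y^*(u)=y_+(1/u)=\overline{y_+(\bar u)}$, by uniqueness.
\end{proof}

If $E>2+2\mu$, then $\re T>2$ near the circle $|u|=1$. So the lemma applies there, and $\re y_+>1$. On the circle itself, $1<y_+<T$.

\begin{defin}
For $E>2+2\mu$ we write
\begin{equation}\label{ck}
\log y_+(u)=2\pi b\,a_2+\sum_{k\ne0}c_ku^k,\qquad a_1=a_2+r,\qquad s_k=k^2c_kc_{-k}.
\end{equation}
The quantum mirror map is $(E,r)\mapsto a=(a_1,a_2)$, and $\mathcal{D}_b\subset\R^2$ is its image. The variables in (\ref{WZH}) are $t_j=4\pi ba_j$, and we put $Q_j=e^{-t_j}$.
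\end{defin}

Observe that passing from the first series in (\ref{WZH}) to the second one amounts to replacing $b$ by $1/b$ at fixed $a$.

\begin{lemma}\label{lemM}
1) One has $\partial_Ea_2>0$, and $a_2\to\infty$ as $E\to\infty$. The map $(E,r,b)\mapsto(a,b)$ is a diffeomorphism onto an open set. Each point of this set has a neighbourhood, complex in $a$ and real in $b$, on which $s_k(a,b)$ is holomorphic in $a$, smooth, and $O(e^{-\delta k})$ together with each of its derivatives, for some $\delta>0$.\\
2) On a fixed bidisc around $0$, $s_k$ is a holomorphic function of $(Q_1,Q_2)$, smooth in $\hbar$, and $O(2^{-k})$ together with each of its derivatives. The set $\mathcal{D}_b$ contains all $a$ with $t_1,t_2$ large.\\
3) If $(E,r)$ is mapped to $a$, then $(E/\mu,-r)$ is mapped to $a^\dagger$.
\end{lemma}

\begin{proof}
1) On the unit circle, $\partial_Ey^{(j)}\ge1/\mu$ by induction, and $y_+>T-1$. The rest follows from the inverse function theorem and Cauchy's inequalities in $u$.

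2) The function $Y=\mu y_+/E$ solves $Y(u)=1-(u+u^{-1})E^{-1}-mE^{-2}/Y(qu)$. By the argument of Lemma~\ref{lemR}, it is close to $1$ and holomorphic in $(E^{-1},mE^{-2})$ near $0$, for $\frac12\le|u|\le2$, and it is smooth in $\hbar$. Put $A=e^{t_1/2}$. The map $(E^{-1},mE^{-2})\mapsto(A^{-1},Q_2)$ is tangent to the identity at $0$, so it can be inverted. Changing the signs of $E$, $A$ and $u$ multiplies $c_k$ by $(-1)^k$. Hence $s_k$ is a function of $Q_1=A^{-2}$ and $Q_2$.

3) This is Aubry duality (see \cite{AS}), and we recall the argument. For $|u|=1$ let $h_N$ be the tridiagonal matrix with diagonal entries $q^ju+(q^ju)^{-1}$, $0\le j<N$, and off-diagonal entries $\mu$. Then $\|h_N\|\le2+2\mu<E$ and $\det(E-h_N)=\prod_{j<N}\mu\,y^{(N-1-j)}(q^ju)$. Take logarithms, average over $u$, divide by $N$ and let $N\to\infty$. We get
$$
2\pi ba_1=\log E-\sum_{\gamma}\frac{\mu^{v(\gamma)}q^{\operatorname{area}(\gamma)}}{|\gamma|\,E^{|\gamma|}} .
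$$
Here $\gamma$ runs over the closed walks in $\mathbb{Z}^2$ starting at $0$, of length $|\gamma|\ge1$, and $v(\gamma)$ is the number of vertical steps. Rotation by a right angle preserves the signed area and exchanges horizontal and vertical steps. So the sum is invariant under $(E,\mu)\mapsto(E/\mu,1/\mu)$, and $a_1$ is replaced by $a_1-r=a_2$.
\end{proof}

For Diophantine $b$ we can now define a real analytic function on the connected set $\mathcal{D}_b$ by
\begin{equation}\label{S}
S(a,b)=\sum_{k\ge1}\frac{\cot\pi kb^2}{k}\,s_k(a,b).
\end{equation}

\section{The free energy in terms of the auxiliary equation}\label{secF}

We recall the $K$-theoretic Nekrasov function of pure $SU(2)$ gauge theory \cite{NY}. We use Laurent polynomials in $q,q_2,A$ with integer coefficients. A star inverts the three variables, a superscript $(k)$ raises them to the $k$-th power, and $\mathbb{E}[\sum n_ww]=\prod(1-w)^{-n_w}$, where $w$ runs over monomials. Put $q_3=qq_2$, $\Pi=(1-q)(1-q_2)$ and $N=A+A^{-1}$. For a partition $\lambda$ let $K_\lambda=\sum_i\sum_{j=1}^{\lambda_i}q^{i-1}q_2^{j-1}$. For a pair of partitions $(\lambda,\nu)$ let
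$$
K=AK_\lambda+A^{-1}K_\nu,\qquad \mathcal{T}=NK^*+q_3NK-\Pi KK^*,\qquad
z=(mq_3)^{|\lambda|+|\nu|}\,\mathbb{E}[\mathcal{T}].
$$
The character $\mathcal{T}$ is a sum of $4(|\lambda|+|\nu|)$ monomials different from $1$. The Nekrasov function is $Z=\sum_{\lambda,\nu}z$. We regard it as a power series in $Q_1=A^{-2}$ and $Q_2=mA^{-2}$, see (\ref{cross}) below. With $q_2=e^{i\eps}$, the free energy is the formal series
$$
F=\sum_{k\ge1}\frac{\cot(k\hbar/2)}{k^2}\,Q_1^k+\lim_{\eps\to0}\eps\log Z .
$$

\begin{theo}\label{teoNS}
Let $b$ be Diophantine. The above limit exists coefficientwise. The series $-\partial_1F=Q_1\partial_{Q_1}F$ converges on the bidisc of Lemma~\ref{lemM}, and its sum is $S(a,b)$. Hence $f$ has the analytic continuation $2S(a,b)+2S(a^\dagger,b)$ to $\mathcal{D}_b$.
\end{theo}

The first step of the proof is Nekrasov's $qq$-character identity \cite{Ne}. The second one is a formal power series version of the saddle point argument of \cite{Po,NPS}.

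\begin{proof}
\emph{First step.} Put $D_\lambda=1-\Pi K_\lambda$ and $\mathcal{S}=N-\Pi K=AD_\lambda+A^{-1}D_\nu$. Define $\mathcal{Y}(u)=-u/\mathbb{E}[\mathcal{S}/u]$. The multiplicities of the monomials of $D_\lambda$ add up to $1$, and the product of these monomials, with multiplicities, is $1$. Therefore $\mathcal{Y}(u)=-1/(u\,\mathbb{E}[u\mathcal{S}^*])$, and the expansion of $\mathcal{Y}$ in powers of $A^{-1}$ is
\begin{equation}\label{Yexp}
\mathcal{Y}(u)=A\exp\Big(-\sum_{k\ge1}\frac{A^{-k}}{k}\big(D_\lambda^{(-k)}u^k+D_\nu^{(k)}u^{-k}\big)\Big).
\end{equation}
Call the monomial that a box contributes to $K$ its content. In $\C\setminus\{0\}$, the zeros of $\mathcal{Y}(u)$ are the contents of the addable boxes, the poles of $\mathcal{Y}(q_3u)$ are the contents of the removable boxes, and all of them are simple. Add a box of content $\chi$, and mark the new quantities by a prime. Then $\mathcal{T}'-\mathcal{T}=\mathcal{S}'/\chi+q_3\chi\mathcal{S}^*$, which gives $z'\mathcal{Y}(q_3\chi)=mz/\mathcal{Y}'(\chi)$. Moreover
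$$
\mathcal{Y}'(u)=\mathcal{Y}(u)\phi(\chi/u),\qquad \phi(v)=\frac{(1-qv)(1-q_2v)}{(1-v)(1-q_3v)},\qquad \phi(v/q_3)=\phi(1/v).
$$
Since $\phi(v)+\phi(1/v)$ is regular at $v=1$, the function
$$
z'\mathcal{Y}'(q_3u)+\frac{mz}{\mathcal{Y}(u)}=z'\mathcal{Y}(q_3u)\,\phi(u/\chi)+\frac{mz}{\mathcal{Y}'(u)}\,\phi(\chi/u)
$$
is regular at $u=\chi$. Write $\langle\,\cdot\,\rangle=Z^{-1}\sum z\,(\cdot)$, a formal series in $m$. All poles cancel in pairs, while $\mathcal{Y}\sim-u$ at $\infty$ and $\mathcal{Y}\sim-1/u$ at $0$. We conclude that
\begin{equation}\label{qq}
\big\langle\mathcal{Y}(q_3u)+m/\mathcal{Y}(u)\big\rangle+q_3u+(q_3u)^{-1}\quad\mbox{does not depend on $u$.}
\end{equation}

\emph{Second step.} We work modulo $m^{L+1}$, with $L$ arbitrary. So we may sum over the partitions with at most $L$ rows. Such pairs are parametrized by the $2L$ nonnegative integers $d_\alpha$ of the form $\lambda_i-\lambda_{i+1}$ or $\nu_i-\nu_{i+1}$; we write $i=i_\alpha$. Put $\mathcal{X}=\sum_{i\le L}q^{i-1}(Aq_2^{\lambda_i}+A^{-1}q_2^{\nu_i})$. Then $\mathcal{S}=q^LN+(1-q)\mathcal{X}$, and the identity $\Pi\mathcal{T}=q_3(N^2-\mathcal{S}\mathcal{S}^*)$ becomes
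$$
(1-q_2)\mathcal{T}=q_2\big[q^LN\mathcal{X}^*-q^{1-L}N\mathcal{X}+(1-q)\mathcal{X}\mathcal{X}^*\big].
$$
The bracket is a finite sum of terms $\pm gq_2^{\ell(d)}$, with $g$ a monomial in $q,A$ and $\ell$ an integral linear form. It vanishes for $d=0$, so we may replace $q_2^{\ell}$ by $q_2^\ell-1$. Each term then contributes the Pochhammer symbol $(gq_2;q_2)_{\ell(d)}^{\pm1}$ to $\mathbb{E}[\mathcal{T}]$. The only terms with $g=1$ and $\ell\not\equiv0$ are the terms $-q_2^{d_\alpha}$, one for each $\alpha$.

Now take $q=e^{i\hbar}$, which is not a root of unity, and $q_2=e^{i\eps}$ with $\eps$ a formal variable. Let $\mathbb{K}=\C(u)((A^{-1}))$ and $\mathcal{O}=\mathbb{K}[[v,\eps]]$, where $v=(v_\alpha)$ stands for $\eps d$. The product formula just obtained shows that
$$
\eps(d_\alpha+1)\,z(d+e_\alpha)=m^{i_\alpha}R_\alpha(\eps d,\eps)\,z(d),
$$
where $e_\alpha$ is the unit vector and $R_\alpha\in\mathcal{O}$ does not depend on $u$. Write any $\varphi\in\mathcal{O}$ as $\varphi(0,\eps)+\sum v_\alpha\varphi_\alpha$. Shifting the index of summation, we find
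\begin{equation}\label{rec}
\langle\varphi\rangle=\varphi(0,\eps)+\sum_\alpha m^{i_\alpha}\big\langle R_\alpha(v,\eps)\,\varphi_\alpha(v+\eps e_\alpha,\eps)\big\rangle .
\end{equation}
By induction on the order in $m$, no $\langle\varphi\rangle$ has a pole at $\eps=0$. Let $v^\circ=O(m)$ be the formal solution of the system $v_\alpha=m^{i_\alpha}R_\alpha(v,0)$. The functional $\varphi\mapsto\varphi(v^\circ,0)$ satisfies (\ref{rec}) at $\eps=0$. The same induction therefore gives
\begin{equation}\label{fact}
\langle\varphi\rangle|_{\eps=0}=\varphi(v^\circ,0).
\end{equation}
Applied to $\eps m\partial_m\log Z=\langle\sum i_\alpha v_\alpha\rangle$, this proves that $F$ exists.

The function $\mathcal{Y}$ is a unit of $\mathcal{O}$; let $Y_0(u)$ be its value at $(v^\circ,0)$. By (\ref{qq}) and (\ref{fact}),
$$Y_0(u)+m/Y_0(u/q)=\mathcal{E}-u-u^{-1},$$
with $\mathcal{E}=A+A^{-1}+O(m)$ independent of $u$. By (\ref{Yexp}), $\log(Y_0/A)$ has no constant term in $u$. These two conditions determine $Y_0$ and $\mathcal{E}$ order by order in $m$, because the constant term of $(A+A^{-1}-u-u^{-1})^{-1}$ is $(A-A^{-1})^{-1}\ne0$. They are satisfied by $\mu y_+(1/u)$ and $E$, as functions of $A=e^{t_1/2}$ and $m$. Comparing (\ref{Yexp}) with (\ref{ck}), we see that $s_k$ is the value of $Q_1^kD_\nu^{(k)}D_\lambda^{(-k)}$ at $(v^\circ,0)$.

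\emph{Third step.} The part of $\mathcal{T}$ that depends on $A$ is $Q_1\mathcal{U}+q_3Q_1^{-1}\mathcal{U}^*$, where
$$\mathcal{U}=K_\lambda^*+q_3K_\nu-\Pi K_\nu K_\lambda^*=q_3(1-D_\nu D_\lambda^*)/\Pi .$$
The multiplicities in $\mathcal{U}$ add up to $|\lambda|+|\nu|$. Hence, up to a factor independent of $Q_1$ and $Q_2$,
\begin{equation}\label{cross}
z=Q_2^{|\lambda|+|\nu|}\,\mathbb{E}\big[Q_1(1+q_3^{-1})\,\mathcal{U}\big].
\end{equation}
At fixed $Q_2$ it follows that
$$
\eps\,Q_1\partial_{Q_1}\log Z=\sum_{k\ge1}\frac{\eps\,(1+q_3^k)}{(1-q^k)(1-q_2^k)}\,Q_1^k\,\big\langle1-D_\nu^{(k)}D_\lambda^{(-k)}\big\rangle .
$$
At $\eps=0$ this equals $\sum_kk^{-1}\cot(k\hbar/2)(s_k-Q_1^k)$. So $Q_1\partial_{Q_1}F$ is the Taylor series of (\ref{S}), which converges normally on the bidisc by Lemma~\ref{lemM}.
\end{proof}

\section{Compensation of the small divisors}\label{secSD}

Let $\mathcal{D}$ be the open set of pairs $(a,b)$ with $a\in\mathcal{D}_b\cap\mathcal{D}_{1/b}$. By Lemma~\ref{lemM} it is invariant under $a\mapsto a^\dagger$. The next lemma rests on Chambers' formula \cite{Ch}, whose relevance for (\ref{O}) was discovered in \cite{HKT}.

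\begin{lemma}\label{lemCh}
If $(a,b)\in\mathcal{D}$ and $kb^2=l$ with positive integers $k,l$, then $s_k(a,b)=s_l(a,1/b)$.
\end{lemma}

\begin{proof}
Write $b^2=l_0/k_0$ in lowest terms. Then $w=u^{k_0}=\tilde u^{l_0}$ and $\rho=\mu^{k_0}=\tilde\mu^{l_0}$ are the same for $b$ and for $1/b$. By the relation $MG=(\sigma G)\Lambda$, the product $Y=\prod_{j<k_0}y_+(q^ju)$ is an eigenvalue of the unimodular matrix $(\sigma^{k_0-1}M)\cdots(\sigma M)M$. The trace of this matrix is a Laurent polynomial in $u$ of degree $k_0$, invariant under $u\mapsto qu$, with extreme terms $-w^{\pm1}/\rho$. Thus
$$Y+Y^{-1}=\Delta-(w+w^{-1})/\rho,\qquad Y>1\ \mbox{ for }|w|=1,$$
with a real constant $\Delta$. The same holds for $1/b$, with a constant $\tilde\Delta$. The mean of $\log Y$ over the circle is strictly increasing in $\Delta$. It equals $2\pi bk_0a_2=2\pi l_0a_2/b$, which is also the mean of $\log\tilde Y$. Hence $\Delta=\tilde\Delta$ and $Y=\tilde Y$. The coefficient of $w^j$ in $\log Y$ gives $k_0c_{jk_0}=l_0\tilde c_{jl_0}$ for $j\ne0$.
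\end{proof}

\begin{theo}\label{teoSD}
The function $\Sigma(a,b)=S(a,b)+S(a,1/b)$, defined for Diophantine $b$, extends to a smooth function on $\mathcal{D}$ which is real analytic in $a$. For fixed $b$, its derivatives in $a$ are bounded for large $a_1,a_2$.
\end{theo}

\begin{proof}
Put $\vartheta=b^2$ and fix $(a^0,b_0)\in\mathcal{D}$. Choose a polydisc around $a^0$ and $0<\eta<\frac14\min(1,\vartheta_0)$ such that the estimates of Lemma~\ref{lemM} hold there, for $b$ and for $1/b$, whenever $|\vartheta-\vartheta_0|\le2\eta$. Let $\chi$ be smooth, supported in $(-\eta,\eta)$ and equal to $1$ near $0$. For $|\vartheta-\vartheta_0|<\eta$ write
$$
\frac{\cot\pi k\vartheta}{k}=\sum_{l\ge1}\frac{\chi(k\vartheta-l)}{\pi k(k\vartheta-l)}+\rho_k(\vartheta),\qquad
\frac{\cot(\pi l/\vartheta)}{l}=-\sum_{k\ge1}\frac{\vartheta\,\chi(k\vartheta-l)}{\pi l(k\vartheta-l)}+\tilde\rho_l(\vartheta).
$$
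The functions $\rho_k$, $\tilde\rho_l$ are smooth, and each of their derivatives grows at most polynomially in the index. Their contribution to $\Sigma$ therefore converges with all its derivatives. The remaining contribution is
$$
\sum_{k,l\ge1}\frac{\chi(k\vartheta-l)}{\pi k}\cdot\frac{k^{-1}s_k(a,b)-\vartheta\,l^{-1}s_l(a,1/b)}{\vartheta-l/k}.
$$
Only pairs with $|l/k-\vartheta_0|<2\eta$ occur. For these, the last numerator vanishes at $\vartheta=l/k$. This is Lemma~\ref{lemCh} for real $a$, and it follows by analytic continuation for complex $a$. The quotient is thus the mean of the $\vartheta$-derivative of the numerator between $l/k$ and $\vartheta$. It is smooth, and it decreases exponentially in $k$ together with each derivative. So the double series converges with all its derivatives. By part 2) of Lemma~\ref{lemM}, these estimates are uniform for large real $a_1,a_2$.
\end{proof}

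\begin{defin}
For $(a,b)\in\mathcal{D}$ we put
$$\Phi(a,b)=8\pi a_1a_2-\frac{\pi}{3}(b^2+b^{-2})+2\Sigma(a,b)+2\Sigma(a^\dagger,b).$$
\end{defin}

By Theorem~\ref{teoNS}, $\Phi$ is the left-hand side of (\ref{WZH}) for Diophantine $b$. For the other values of $b$ it is the unique continuous extension of that expression. Clearly $\Phi(a,b)=\Phi(a,1/b)$.

\section{Estimates for the eigenfunctions and the transformed problem}\label{secE}

The operator (\ref{O}) is realized as the self-adjoint operator $H_{r,b}$ in $L^2(\R)$ associated with the closed form
$$
\mathfrak{h}[\varphi]=\int_\R2\cosh(2\pi bx)|\varphi(x)|^2dx+\mu\int_\R2\cosh(2\pi bp)|\hat\varphi(p)|^2dp .
$$
The form domain is compactly embedded in $L^2$, and all eigenvalues satisfy $E_n(r,b)>2+2\mu$. The operator commutes with parity and with complex conjugation. Each eigenspace is therefore spanned by real functions that are even or odd, and we only consider eigenfunctions of this kind.

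Let $\mathcal{G}$ be the space of entire functions with Gaussian decay on every horizontal strip. On $\mathcal{G}$ the operator acts as $u+u^{-1}+\mu(\sigma+\sigma^{-1})$. The space $\mathcal{G}$ is a form core. Indeed, translations and modulations act strongly continuously on the form domain, with norms of at most exponential growth. So convolution with a narrow Gaussian, followed by multiplication by a wide one, converges strongly to the identity.

\begin{lemma}\label{lemE}
1) $E_n(r,b)$ is continuous in $b$.\\
2) For fixed $n$ and $b$, $r^2(E_n(r,b)-2)\to\pi^2b^2(n+1)^2/4$ as $r\to-\infty$.
\end{lemma}

\begin{proof}
1) The min-max principle with trial spaces in $\mathcal{G}$ gives upper semicontinuity. If $b_j\to b$, the first $n+1$ normalized eigenfunctions have bounded second moments in $x$ and in $p$. So they converge in $L^2$ along a subsequence. Fatou's lemma on the span of the limits gives lower semicontinuity.

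2) Put $R=-r$. We have $2\cosh(2\pi bx)-2\ge(2\pi bx)^2$, and $2\mu\cosh(2\pi bp)\ge1$ for $|p|>R$. In the variable $s=p/R$ it follows that $R^2(H_{r,b}-2)\ge-b^2\partial_s^2+R^2\mathbf{1}_{|s|>1}$. The levels of this square well tend to the Dirichlet levels $\pi^2b^2(n+1)^2/4$ of $[-1,1]$.

For the opposite bound, let $\phi$ range over an $(n+1)$-dimensional space of smooth functions supported in $[-1+\eta,1-\eta]$, and put $\varphi(x)=R^{1/2}\hat\phi(-Rx)e^{-\pi x^2}$. By dominated convergence, $\|\varphi\|\to\|\phi\|$ and $R^2\int(2\cosh2\pi bx-2)|\varphi|^2\to b^2\|\phi'\|^2$. The function $\hat\varphi$ is the convolution of $R^{-1/2}\phi(p/R)$ with $e^{-\pi p^2}$. By Young's inequality the second term of $\mathfrak{h}[\varphi]$ is $O(e^{-2\pi b\eta R})\|\phi\|^2$. Optimizing over the space of functions $\phi$ ends the proof.
\end{proof}

The next lemma uses coherent states, which were applied to (\ref{O}) in \cite{LST}.

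\begin{lemma}\label{lemEnt}
Every eigenfunction $\psi$ is entire, has at most exponential growth on each horizontal strip, and solves (\ref{eq}). If $\psi\in L^2$ and $E$ depend analytically on $r$, then $\psi$ is jointly analytic in $(x,r)$.
\end{lemma}

\begin{proof}
The function $V(\xi,s)=\int\psi(x)e^{-\pi(x-\xi)^2-2\pi isx}dx$ is bounded on $\R^2$. Testing the eigenvalue equation against these Gaussians gives
$$
e^{-\pi b^2}E\,V(\xi,s)=\sum_\pm\Big(e^{\pm2\pi b\xi}\,V(\xi\pm b,s)+\mu\,e^{\pm2\pi b(s+i\xi)}\,V(\xi,s\pm b)\Big).
$$
Solve this for $V(\xi,s+b)$ if $s\ge0$, and for $V(\xi,s-b)$ if $s\le0$. Induction on $N$ yields $|V(\xi,s)|\le C_Ne^{2\pi bN(|\xi|-|s|)}$ for all $N\ge0$. Hence
$$\psi(x)=e^{\pi(x-\xi)^2}\int_\R V(\xi,s)e^{2\pi isx}ds$$
is entire, and the choice $\xi=\re x$ gives the growth estimate. We may now move the shifts from the Gaussians to $\psi$ by Cauchy's theorem, which gives (\ref{eq}). In an analytic family, the recursion and the bounds hold uniformly for $r$ in a complex neighbourhood. This proves the last claim.
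\end{proof}

The use of a pair of dual equations for the $q$-Toda chain goes back to \cite{KLS}. We derive the second equation from the first by the Casoratian argument of V.~Buslaev and A.~Fedotov \cite{BF}. Put
$$e(x)=\exp(i\pi x^2-2\pi irx-\pi\omega x),\qquad\mbox{so that}\quad \sigma e=-\frac{u}{\mu}\,e,\quad \ts e=-\frac{\tilde u}{\tilde\mu}\,e .$$

\begin{theo}\label{teoE}
Let $b$ be Diophantine, and let $\psi$ be an eigenfunction of $H_{r,b}$ with eigenvalue $E$.\\
1) For large $\re x$ one has $\psi=\psi_++\psi_-$ with $\psi_-(x)=\overline{\psi_+(\bar x)}$. There are $C\ne0$ and $\delta>0$ such that, on each horizontal strip,
\begin{equation}\label{asy}
\psi_+(x)=e(x)\big(C+O(e^{-\delta\re x})\big),\qquad\re x\to+\infty .
\end{equation}
2) The function $W=\psi\,\sigma\ts\psi-\sigma\psi\,\ts\psi$ is a nonzero constant.\\
3) The eigenvalue $E$ is simple.\\
4) $\psi$ is also an eigenfunction of $H_{r,1/b}$.
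\end{theo}

\begin{proof}
1) and 2). Lemma~\ref{lemR} applies for large $|u|$. It gives the decomposition, and $\psi_+\not\equiv0$. Since $|y_+-T|<1$, the function $\log(-\mu y_+/u)$ is a convergent series in $1/u$ without constant term. As $b$ is Diophantine, it equals $\sigma\ell-\ell$ for another such series $\ell$. Then $\psi_+e^{-\ell}/e(x)$ is $\sigma$-invariant, hence a function of $\tilde u$. By Lemma~\ref{lemEnt} and (\ref{proj}) it has at most a pole at $\tilde u=\infty$. So (\ref{asy}) holds with $C\ne0$ and an additional factor $\tilde u^{k}$, $k\in\mathbb{Z}$. On the real axis,
$$e^{\pi bx}\psi(x)=2e^{(2k-1)\pi x/b}\big(\re(Ce^{i\pi x^2-2\pi irx})+o(1)\big).$$
This function is square integrable, which forces $k\le0$. Using parity, we obtain on each horizontal strip
\begin{equation}\label{bound}
\psi(x)=O\big(e^{2\pi|\re x|(|\im x|-\omega/2)}\big).
\end{equation}

For two solutions of (\ref{eq}) the Casoratian $[\varphi_1,\varphi_2]=\varphi_2\,\sigma\varphi_1-\varphi_1\,\sigma\varphi_2$ is $\sigma$-invariant. The function $\ts\psi$ solves (\ref{eq}), and $W=[\ts\psi,\psi]$. By (\ref{bound}), $W$ is bounded on the strip $0\le\im x\le\omega$, whose width exceeds $b$. So $W$ is constant. If $W=0$, then $\ts\psi/\psi$ is $\sigma$-invariant, and (\ref{proj}) gives $\ts\psi_+/\psi_+=\ts\psi_-/\psi_-$. This is impossible, because as $x\to+\infty$ the first quotient tends to $\infty$ and the second one to $0$. Hence $W\ne0$. If $k<0$, the bound (\ref{bound}) would gain an exponential factor and $W$ would tend to $0$. So $k=0$.

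3) Every solution $\varphi$ of (\ref{eq}) satisfies
\begin{equation}\label{cramer}
W\varphi=[\varphi,\psi]\,\ts\psi+[\ts\psi,\varphi]\,\psi .
\end{equation}
Let $\varphi$ be another eigenfunction for $E$. By (\ref{bound}), $[\varphi,\psi]$ tends to $0$ at both ends of the strip $0\le\im x\le b$, and $[\ts\psi,\varphi]$ is bounded there. So the first is zero and the second is constant.

4) Take $\varphi=\ts^{-1}\psi$ in (\ref{cramer}). Since $[\ts^{-1}\psi,\psi]=-W$, we get
\begin{equation}\label{dual}
\ts\psi+\ts^{-1}\psi=\tilde T\psi,\qquad \tilde T=[\ts\psi,\ts^{-1}\psi]/W .
\end{equation}
The function $\tilde T$ is entire, $\sigma$-invariant, even, and real on $\R$. By Lemma~\ref{lemR}, $\psi_+$ also solves (\ref{dual}). So (\ref{asy}) gives $\tilde T\sim-\tilde u/\tilde\mu$ as $\re x\to+\infty$. Hence $\tilde T=(\tilde E-\tilde u-\tilde u^{-1})/\tilde\mu$ with a real constant $\tilde E$. By (\ref{bound}), the functions $e^{\pi|x|/b}\psi(x)$ and $\psi(x+iy)$, $|y|\le1/(2b)$, are $O(e^{-\pi b|x|})$ for real $x$. So $\psi$ lies in the form domain of $H_{r,1/b}$. Testing (\ref{dual}) against the core $\mathcal{G}$ shows that it is an eigenfunction, with eigenvalue $\tilde E$.
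\end{proof}

The forms $\mathfrak{h}$ have a domain independent of $r$ and depend analytically on $r$. Since the eigenvalues are simple, $E_n$ is analytic in $r$, and its eigenfunction can be chosen locally analytic in $r$ \cite[Chapter VII, \S4]{Kato}. We fix such a choice $\psi$ and put $\theta=\arg C$.

We turn to the transformed problem. The Fourier transform conjugates $H_{r,b}$ to $\mu H_{-r,b}$. So $\hat\psi$ (if $\psi$ is even) or $-i\hat\psi$ (if $\psi$ is odd) is a real eigenfunction of $H_{-r,b}$, with eigenvalue $E/\mu$. Let $\hat\theta$ be the argument of its constant in (\ref{asy}).

\begin{prop}\label{propT}
Modulo $2\pi$, the quantity $\theta+\hat\theta-\pi r^2$ is locally constant in $r$.
\end{prop}

\begin{proof}
Let $h=\omega$ and $I(p)=\int_{-ih}^{+\infty}\psi(x)e^{-2\pi ixp}dx$. For real $p$ we have $\hat\psi=I\pm\bar I$, according to the parity of $\psi$. Take $x_0$ large, and let $p\to+\infty$. The segment from $-ih$ to $x_0-ih$ contributes $O(e^{-2\pi hp})$ to $I$. On the rest of the path we write $\psi=\psi_++\psi_-$. By (\ref{asy}), the path for $\psi_-$ can be moved to $\im x=-h$, and it also contributes $O(e^{-2\pi hp})$. The end of the path for $\psi_+$ can be moved to $+\infty+ih$. Hence
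$$
I(p)=e^{i\pi/4}e^{-i\pi(p+r)^2}(\mathcal{L}g)(p+r)+O(e^{-2\pi hp}),\qquad g(x)=e^{-i\pi x^2+2\pi irx}\psi_+(x).
$$
Proposition~\ref{propL} with $c=\pi\omega$ now gives
$$
I(p)=Ce^{i\pi(1+\omega^2)/4-i\pi r^2-\pi\omega r}\;e^{-i\pi p^2-2\pi irp-\pi\omega p}\,(1+o(1)).
$$
The last exponential is the conjugate of the function $e(p)$ attached to $-r$. Comparing with Theorem~\ref{teoE} for the transformed problem, we get $\hat\theta=\pi r^2-\theta$ up to a constant that depends only on $b$ and on the parity.
\end{proof}

\section{A conservation law}\label{secC}

In this section $b$ is Diophantine and $\psi$ is the analytic family of eigenfunctions chosen above. Its eigenvalues for $H_{r,b}$ and $H_{r,1/b}$ are $E$ and $\tilde E$; the latter is analytic in $r$ by (\ref{dual}). A dot denotes the derivative in $r$ along the family, and a prime the derivative in $x$.

Lemma~\ref{lemR} applies to both equations (\ref{eq}) and (\ref{dual}) in two regions, locally uniformly in $r$. The first one is an \emph{outer region} $\re x>x_0$. Since $E>2+2\mu$ and $\tilde E>2+2\tilde\mu$, there is also an \emph{inner region} $|\re x|<x_1$. In each region $\psi_\pm$ denotes the decomposition (\ref{proj}).

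\begin{lemma}\label{lemJ}
1) In both regions, $\ts\psi_\pm=\tilde y_\pm\psi_\pm$.\\
2) In the outer region, $\psi_+=C\,e(x)\,e^{\ell+\tilde\ell}$, where $\ell$ and $\tilde\ell$ are convergent series without constant term in $1/u$ and $1/\tilde u$. Both $C$ and these series are analytic in $r$.\\
3) The image $a$ of $(E,r)$ under the mirror map for $b$ equals the image $\tilde a$ of $(\tilde E,r)$ under the mirror map for $1/b$. In the inner region, with $\gamma\ne0$ depending only on $r$,
\begin{equation}\label{inner}
\psi_+=\gamma\exp\Big(2\pi ia_2x+\sum_{k\ne0}\frac{c_ku^k}{q^{-k}-1}+\sum_{k\ne0}\frac{\tilde c_k\tilde u^k}{\tilde q^{-k}-1}\Big),\qquad\psi_-(x)=\pm\psi_+(-x).
\end{equation}
\end{lemma}

\begin{proof}
1) The function $\psi_+$ solves (\ref{dual}). Let $\varphi$ be its minus component for that equation. By the commutation rules of Lemma~\ref{lemR}, $\ts\varphi=\tilde y_-\varphi$ and $\sigma\varphi=y_+\varphi$. On a vertical line, the first relation keeps $\varphi$ bounded as $\im x\to-\infty$. The second one makes it unbounded unless it vanishes. So $\varphi=0$. The same argument applies to $\psi_-$.

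2) Take $\ell$ as in the proof of Theorem~\ref{teoE}, and let $\tilde\ell$ be its analogue for $1/b$. They are analytic in $r$ by Lemma~\ref{lemR}. The function $\psi_+e^{-\ell-\tilde\ell}/e(x)$ has the incommensurable periods $ib$ and $i/b$, so it is constant in $x$.

3) The formula for $\psi_-$ follows from parity, and it shows that $\psi_+\not\equiv0$. Define a function $\gamma$ by (\ref{inner}). Then $\sigma\gamma=\gamma$, so $\gamma$ is bounded on the imaginary axis. Also $\ts\gamma=e^{2\pi(\tilde a_2-a_2)/b}\gamma$. Hence $\tilde a_2=a_2$, and $\gamma$ is constant in $x$.
\end{proof}

\begin{theo}\label{teoC}
Along the family,
$$\frac{d}{dr}\Big(2\pi a_2^2+\Sigma(a,b)-2\pi r^2+2\theta\Big)=0 .$$
\end{theo}

\begin{proof}
\emph{First step: a quantity independent of $x$.} For scalar functions put $\{f_1,f_2\}=\dot f_1f_2'-f_1'\dot f_2$. For invertible matrix functions put
$$c(g,h)=\tr\big(g^{-1}\dot g\,h'h^{-1}-g^{-1}g'\,\dot hh^{-1}\big).$$
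This is the Polyakov--Wiegmann cocycle \cite{PW}. Leibniz's rule gives
\begin{equation}\label{coc}
c(g,h)+c(gh,k)=c(g,hk)+c(h,k),\qquad c(h^t,g^t)=-c(g,h).
\end{equation}
Consider the entire matrix
$$\Psi=\begin{pmatrix}\sigma\ts\psi&\sigma\psi\\ \ts\psi&\psi\end{pmatrix},\qquad\det\Psi=W\ne0 .$$
With $M$ as in (\ref{mat}) and $B=\tilde M^t$, we have $\sigma\Psi=M\Psi$, $\ts\Psi=\Psi B$, $\ts M=M$ and $\sigma B=B$. So (\ref{coc}) for the triple $(M,\Psi,B)$ reads $(\ts-1)c(M,\Psi)=(\sigma-1)c(\Psi,B)$. Therefore the entire function
$$J=\int_x^{x-i/b}c(M,\Psi)-\int_x^{x-ib}c(\Psi,B)$$
does not depend on $x$.

\emph{Second step: diagonalization.} In either region, Lemma~\ref{lemJ} gives $\Psi=GU$, where $U=D\tilde G^t$ and $D=\operatorname{diag}(\psi_+,\psi_-)$. Moreover $\sigma U=\Lambda U$ and $\ts U=UB$. From (\ref{coc}) and $MG=(\sigma G)\Lambda$ we obtain
\begin{align*}
c(M,GU)&=c(\Lambda,U)+(\sigma-1)c(G,U)+c(M,G)-c(\sigma G,\Lambda),\\
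c(GU,B)&=c(U,B)+(\ts-1)c(G,U).
\end{align*}
The terms with $c(G,U)$ cancel in $J$. Indeed, both integrals equal $(\sigma-1)(\ts-1)$ applied to a primitive of $c(G,U)$.

We claim that $c(M,G)=c(\sigma G,\Lambda)$. Put $\Delta=y_+-y_-$, and let $d$ be either derivative. From $\sigma y_\pm+1/y_\pm=\sigma T$ we get
$$\sigma\Delta=\Delta/(y_+y_-),\qquad\{\sigma T,\log y_\pm\}=\{\sigma y_\pm,\log y_\pm\}.$$
The only nonzero entry of $M^{-1}dM$ is $-d\sigma T$, in position $(2,1)$. The $(1,2)$ entry of $dG\,G^{-1}$ is $(d\log y_--d\log y_+)/\sigma\Delta$. The diagonal entries of $G^{-1}dG$ are $dy_+/\Delta$ and $-dy_-/\Delta$. Hence both sides of the claim equal
$$\frac{\{\sigma y_+,\log y_+\}-\{\sigma y_-,\log y_-\}}{\sigma\Delta}.$$
So $J$ is unchanged if $(M,\Psi,B)$ is replaced by $(\Lambda,U,B)$. Transposing and exchanging $b$ with $1/b$, we remove $\tilde G^t$ in the same way. The result is
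\begin{equation}\label{Jab}
J=\sum_\pm\Big(\int_x^{x-i/b}\{\log y_\pm,\log\psi_\pm\}+\int_x^{x-ib}\{\log\tilde y_\pm,\log\psi_\pm\}\Big).
\end{equation}

\emph{Third step: the outer region.} Let $C_+=C$ and $C_-=\bar C$. Up to constants, and to terms that are exponentially small with their derivatives,
$$\log y_\pm=\pm2\pi b(x-r),\qquad \log\psi_\pm=\pm i\pi(x^2-2rx)-\pi\omega x+\log C_\pm .$$
So $\{\log y_\pm,\log\psi_\pm\}$ tends to $\mp2\pi b\,(\mp2\pi ir-\pi\omega+\dot C_\pm/C_\pm)$ as $\re x\to+\infty$. The sum over the two signs is $4\pi ib(2\pi r-\dot\theta)$. The same holds with $1/b$ in place of $b$, and (\ref{Jab}) gives
\begin{equation}\label{Jout}
J=8\pi(2\pi r-\dot\theta).
\end{equation}

\emph{Fourth step: the inner region.} Insert (\ref{ck}) and (\ref{inner}) into $\{\log y_+,\log\psi_+\}$. The term $-2\pi i\dot a_2\,x(\log y_+)'$, integrated by parts from $x$ to $x-i/b$, gives a multiple of $\log y_+(x)-2\pi ba_2$. This has mean zero on the imaginary axis. The other terms form an absolutely convergent series in the monomials $u^k\tilde u^l$. Since $b^2$ is irrational, only $k=l=0$ contributes to its mean, which is
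$$
4\pi^2ib\,a_2\dot a_2+2\pi b\sum_{k\ne0}\frac{k\,(\dot c_kc_{-k}+c_k\dot c_{-k})}{q^{-k}-1}
=2\pi ib\,\frac{d}{dr}\big(\pi a_2^2+S(a,b)\big).
$$
Here we used $(q^{-k}-1)^{-1}-(q^k-1)^{-1}=i\cot\pi kb^2$. So the first integral in (\ref{Jab}), with the plus sign, has mean $2\pi\frac{d}{dr}(\pi a_2^2+S(a,b))$. The second one has the same mean with $1/b$ in place of $b$. For the minus sign, $a_2$ and $c_k$ are replaced by $-a_2$ and $-q^{-k}c_{-k}$, and similarly for $\tilde c_k$. This does not change the result. As $J$ equals its own mean,
$$J=4\pi\frac{d}{dr}\big(2\pi a_2^2+\Sigma(a,b)\big).$$
Comparison with (\ref{Jout}) proves the theorem.
\end{proof}

\section{The quantization condition for real $\hbar$}\label{secM}

One more computation is needed, in the limit $m\to0$. There the small divisors are summed by a Laplace integral whose path stays away from the poles that produce them.

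\begin{lemma}\label{lemLim}
Let $b$ be Diophantine, and let $a$ be the image of $(E_n(r,b),r)$. As $r\to-\infty$,
$$8\pi a_1a_2\to2\pi(n+1),\qquad\Sigma(a^\dagger,b)\to0,\qquad\Sigma(a,b)\to\frac{\pi}{6}(b^2+b^{-2})-\frac{\pi}{2}.$$
\end{lemma}

\begin{proof}
Write $E=2\cosh2\pi b\alpha$ with $\alpha>0$. By Lemma~\ref{lemE}, $\alpha\sim(n+1)/(4|r|)$. The next estimates use only the inequality $\alpha\ge c/|r|$ and the fact that $\mu$ is exponentially small in $|r|$.

For $|\re x|\le\alpha/2$ we have $|\mu T|\ge2\cosh2\pi b\alpha-2\cosh\pi b\alpha\ge c'r^{-2}$. Hence $\log y_+=\log T+O(\mu^2r^4)$ there. Since $\mu T=e^{2\pi b\alpha}(1-e^{-2\pi b\alpha}u)(1-e^{-2\pi b\alpha}u^{-1})$, Cauchy's inequalities give
$$a_1=\alpha+O(\mu^2r^4),\qquad s_k(a,b)=e^{-4\pi ba_1k}+O\big(k^2\mu^2r^4e^{-\pi b\alpha k}\big).$$
As $b$ is Diophantine, it follows that
\begin{equation}\label{S1}
S(a,b)=\sum_{k\ge1}\frac{\cot\pi kb^2}{k}\,e^{-4\pi ba_1k}+o(1).
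\end{equation}
For the transformed problem, $T$ is replaced by $E-\mu(u+u^{-1})$. On the annulus $\mu^{1/2}\le|u|\le\mu^{-1/2}$ its real part exceeds $2$. The corresponding $y_+$ satisfies $\re y_+>1$ and $|y_+-E|\le2$, so $\log(y_+/E)$ is uniformly bounded. Therefore $s_k(a^\dagger,b)=O(k^2\mu^k)$, and
\begin{equation}\label{S2}
S(a^\dagger,b)\to0 .
\end{equation}

Now write $\tilde E=2\cosh(2\pi\tilde\alpha/b)$. On the unit circle $\tilde y_+<\tilde T$, so $\tilde\alpha\ge\tilde a_1=a_1\ge c/|r|$. Hence (\ref{S1}) and (\ref{S2}) also hold with $1/b$ in place of $b$. Since $a_2=a_1+|r|$, the first two limits follow.

For the third one, observe that the two series (\ref{S1}), for $b$ and for $1/b$, add up to the sum of the residues in $\re w>0$ of
$$e^{-4\pi a_1w}\kappa(w),\qquad\kappa(w)=\frac{\pi}{w}\big(1+\cot(\pi bw)\cot(\pi w/b)\big).$$
The function $\kappa$ is odd and decreases exponentially as $|\im w|\to\infty$. Using vertical lines at a fixed distance from the poles, we see that the sum of residues equals
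$$-\frac{1}{2\pi i}\int_\Gamma e^{-4\pi a_1w}\kappa(w)\,dw,$$
where $\Gamma$ goes up the imaginary axis and passes to the right of $0$ along a small half-circle. Let $a_1\to0$. By dominated convergence and oddness, the limit is $-\frac12\operatorname{Res}_0\kappa=-\frac{\pi}{2}\big(1-\frac13(b^2+b^{-2})\big)$.
\end{proof}

\begin{theo}\label{main}
Let $\hbar=2\pi b^2>0$, $m=e^{4\pi br}>0$ and $n\ge0$. Let $a$ be the image of $(E_n(r,b),r)$ under the quantum mirror map. Then:\\
1) The point $a$ is also the image of $(E_n(r,1/b),r)$ under the mirror map for $1/b$. In particular $(a,b)\in\mathcal{D}$.\\
2) The exact quantization condition (\ref{WZH}) holds, that is,
$$\Phi(a,b)=2\pi\Big(n+\frac12\Big).$$
In particular all eigenvalues of (\ref{O}) are simple.\\
3) There is $E_*=E_*(\hbar,m)$ such that a number $E>E_*$ is an eigenvalue of (\ref{O}) if and only if the corresponding value of $\Phi$ belongs to $2\pi(\mathbb{Z}+\frac12)$.
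\end{theo}

\begin{proof}
Suppose first that $b$ is Diophantine. By Lemma~\ref{lemJ}, $(a,b)\in\mathcal{D}$. We apply Theorem~\ref{teoC} to $\psi$ and to the transformed problem, whose image under the mirror map is $a^\dagger$ by Lemma~\ref{lemM}. It shows that
$$2\pi a_2^2+\Sigma(a,b)-2\pi r^2+2\theta\qquad\mbox{and}\qquad2\pi a_1^2+\Sigma(a^\dagger,b)-2\pi r^2+2\hat\theta$$
are locally constant in $r$. Add the two expressions and eliminate $\theta+\hat\theta$ by Proposition~\ref{propT}. Since $a_1^2+a_2^2-r^2=2a_1a_2$, the function
$$4\pi a_1a_2+\Sigma(a,b)+\Sigma(a^\dagger,b)$$
does not depend on $r\in\R$. Hence neither does $\Phi(a,b)$. By Lemma~\ref{lemLim} its value is
$$2\pi(n+1)-\frac{\pi}{3}(b^2+b^{-2})+\frac{\pi}{3}(b^2+b^{-2})-\pi=2\pi\Big(n+\frac12\Big).$$
This is 2). By Theorem~\ref{teoE} and Lemma~\ref{lemJ}, $a$ is the image of some $(E_{n'}(r,1/b),r)$ under the mirror map for $1/b$. Applying 2) to $1/b$ and using $\Phi(a,1/b)=\Phi(a,b)$, we find $n'=n$. This is 1).

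An arbitrary $b>0$ is a limit of Diophantine ones. Statement 1) passes to the limit by Lemmas~\ref{lemM} and~\ref{lemE}. Statement 2) then passes to the limit by Theorem~\ref{teoSD}.

For 3), fix $r$ and $b$. For large $E$ the image $a$ satisfies $(a,b)\in\mathcal{D}$, by Lemma~\ref{lemM}. By Theorem~\ref{teoSD}, $d\Phi/da_2=8\pi(a_1+a_2)+O(1)$. So $\Phi$ is a strictly increasing function of $E$ on a half-line $[E_*,\infty)$, and we may take $E_*=E_{n_0}$ for some $n_0$. If $E>E_*$ and $\Phi=2\pi(n+\frac12)$, then $n>n_0$, and 2) gives $E=E_n$.
\end{proof}

\noindent{\bf Remark:} For rational $b^2$, statement 1) and the proof of Lemma~\ref{lemCh} show that the two Chambers polynomials take the same value at $E_n(r,b)$ and at $E_n(r,1/b)$. This is the algebraic relation between dual spectra found in \cite{HKT}.\medskip

\noindent{\bf Remark:} Statement 2) covers every level, the ground state included. The converse in 3) is proved only above $E_*$: we do not show that $\Phi$ is monotone below that value. Nor do we treat other toric geometries, or the formula for the full spectral determinant conjectured in \cite{GHM}.

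\end{document}
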